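\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}

\title[Logarithmic type II blowup for wave maps]{Type II blowup with a universal logarithmic rate for the 1-corotational wave maps in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study 1-corotational wave maps from $\R^{1+7}$ into $\mathbb S^7$, that is, the energy supercritical equation
$$\pd_t^2u=\pd_r^2u+\frac6r\pd_ru-\frac3{r^2}\sin(2u).$$
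Ghoul, Ibrahim and Nguyen obtained smooth solutions which concentrate the harmonic map $Q$ at the rates $(T-t)^{\ell/2}$, $\ell\ge3$, and predicted a logarithmic correction in the borderline case $\ell=2$. We settle this case. There are smooth compactly supported data for which
$$u(r,t)\sim Q\Big(\frac r{\lambda(t)}\Big),\qquad \lambda(t)\sim c_*\frac{T-t}{|\log(T-t)|^{1/4}},$$
with an explicit universal constant $c_*$. They fill a Lipschitz hypersurface, which is locally the threshold for blowup. We also prove that a smooth solution with $(T-t)|\pd_ru(0,t)|\to\infty$ blows up at exactly this rate, at one of the quantized rates, or faster than every power. The proof combines a comparison principle in the radial direction, a dynamical system on the backward light cone, and Liouville theorems for the inner region.
\end{abstract}

\maketitle

\section{Introduction.}

A wave map $\Phi:\R^{1+d}\to\mathbb S^d$ is 1-corotational if $\Phi(X,t)=(\cos u,\frac X{|X|}\sin u)$ for a function $u=u(r,t)$, $r=|X|$. The wave map system then becomes
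\begin{equation}\label{Pb}
\pd_t^2u=\pd_r^2u+\frac{d-1}r\pd_ru-\frac{d-1}{2r^2}\sin(2u).
\end{equation}
We call data and solutions \emph{smooth} if they extend to $C^\infty$ functions that are odd in $r$. The scaling $u\mapsto u(r/\lambda,t/\lambda)$ preserves \eqref{Pb} and multiplies the energy by $\lambda^{d-2}$, so the problem is critical for $d=2$ and supercritical for $d\ge3$. A solution with finite maximal time $T$ is of type I if $(T-t)\|\nabla u(t)\|_{L^\infty}$ stays bounded, and of type II if it does not.

For $d=2$, Struwe \cite{Str} showed that a singularity must concentrate a harmonic map. Such solutions were constructed, in various equivariance classes, by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, Rapha\"el and Rodnianski \cite{RR} and Jeong \cite{Jeo}. Jendrej, Lawrie and Rodriguez \cite{JLR} related the rate of concentration to the radiation.

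For $d\ge3$ there is the type I solution $2\arctan\big(r/(\sqrt{d-2}\,(T-t))\big)$, see \cite{Sha,TS,BB}. For its stability we refer to Donninger \cite{Don}, Glogi\'c \cite{Glo}, and Donninger and Moscatelli \cite{DM}. When $3\le d\le6$, Biernat, Bizo\'n and Maliborski \cite{BBM} gave numerical evidence that a second self-similar solution governs the threshold for blowup. They pointed out that the threshold is of a different nature in higher dimensions.

When $d\ge7$, the stationary solution $Q$ of \eqref{Pb} with $Q(0)=0$ and $Q'(0)=1$ is increasing and satisfies (see Biernat \cite{Bie})
\begin{equation}\label{Qas}
\frac\pi2-Q(r)\sim\frac{a_0}{r^\gamma}\quad\text{as }r\to\infty,\qquad a_0>0,\quad \gamma=\frac12\big(d-2-\sqrt{d^2-8d+8}\big)\in(1,2].
\end{equation}
Following Merle, Rapha\"el and Rodnianski \cite{MRR} and Collot \cite{Col}, Ghoul, Ibrahim and Nguyen \cite[Theorem 1.1]{GIN} constructed smooth solutions which concentrate $Q$ at the rate $\lambda(t)\sim c(T-t)^{\ell/\gamma}$, for every integer $\ell>\gamma$. The endpoint $\ell=\gamma$ occurs only for $d=7$ and $\ell=2$, and it was left open. In \cite[Remark 1.2]{GIN} the authors expect a rate $(T-t)|\log(T-t)|^{-\nu}$ with some unknown $\nu>0$. The corresponding endpoint for the harmonic map heat flow was analysed formally by Biernat \cite{Bie} and rigorously by Ghoul \cite{Gho}; there the rate is $\sqrt{T-t}/|\log(T-t)|$.

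In this paper we solve the endpoint problem for wave maps. From now on
$$d=7,\qquad\gamma=2.$$
If $f$ is smooth, then $f/r$ is a smooth radial function on $\R^9$. We use the corotational Sobolev norms
$$\|(f_0,f_1)\|_\mu=\|f_0/r\|_{\dot H^\mu(\R^9)}+\|f_1/r\|_{\dot H^{\mu-1}(\R^9)}.$$
We say that $u$ \emph{concentrates $Q$ at the scale $\lambda(t)$} if
\begin{equation}\label{conc}
u(r,t)=Q\Big(\frac r{\lambda(t)}\Big)+\varepsilon\Big(\frac r{\lambda(t)},t\Big),\qquad
\lim_{t\to T}\big\|\big(\varepsilon(t),\,\lambda\,(\pd_tu)(\lambda\,\cdot,t)\big)\big\|_\mu=0\quad\text{for all }\mu>\frac72.
\end{equation}

Our initial data are explicit. Fix $\chi\in C_c^\infty([0,\infty))$ with $\chi=1$ on $[0,20]$. Fix an even $\zeta\in C_c^\infty((-1,1))$ with $\zeta(x)=1-x^2$ for $|x|\le\frac12$ and $0\le\zeta\le\frac34$ elsewhere. For $A\in[0,2]$ let
\begin{equation}\label{data}
u(r,0)=\chi(r)Q\Big(\frac r{\lambda_0}\Big)+h_0(r),\qquad \pd_tu(r,0)=A\,\frac{a_0\lambda_0^2}{r^3}\,\zeta(r-10)+h_1(r).
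\end{equation}
Here $h=(h_0,h_1)$ is any smooth compactly supported perturbation, measured by $\|h\|=\|h/r\|_{H^{12}\times H^{11}(\R^9)}$.

\begin{theorem}[Type II blowup in the borderline case]\label{T1}
For every sufficiently small $\lambda_0>0$ there are $\varrho>0$ and a Lipschitz function $A_*:\{\|h\|\le\varrho\}\to(0,2)$ such that the solution $u$ with data \eqref{data} and its maximal time $T$ have the following properties.

$(i)$ (Threshold) If $0\le A<A_*(h)$, then $T>12$. If $A_*(h)\le A\le2$, then $T\le12$.

$(ii)$ (Blowup on the threshold) If $A=A_*(h)$, then $u$ concentrates $Q$ at the scale
\begin{equation}\label{rate}
\lambda(t)=\Big(\frac3{512\,a_0^2}\Big)^{1/4}\frac{T-t}{|\log(T-t)|^{1/4}}\,\big(1+o_{t\to T}(1)\big),
\end{equation}
and its profile at the blowup time satisfies
\begin{equation}\label{final}
u(r,T)=\frac\pi2-\frac{1+o_{r\to0}(1)}{16\sqrt{6|\log r|}}.
\end{equation}
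\end{theorem}

The second theorem shows that this law is not an artefact of the construction.

\begin{theorem}[Classification of the rates]\label{T2}
There are absolute constants $K_0,\eta_0>0$ with the following property. Let $u$ be a solution with smooth compactly supported data and $T<\infty$. Assume that
\begin{equation}\label{hyp}
\liminf_{t\to T}\,(T-t)|\pd_ru(0,t)|>K_0\qquad\text{or}\qquad\liminf_{t\to T}|u(T-t,t)|>\frac\pi2-\eta_0.
\end{equation}
Then, after replacing $u$ by $-u$ if necessary, exactly one of the following holds.

$(i)$ $u$ concentrates $Q$ at the scale \eqref{rate}, and \eqref{final} holds.

$(ii)$ $u$ concentrates $Q$ at a scale $\lambda(t)\sim c(T-t)^{\ell/2}$, with $c>0$ and an integer $\ell\ge3$.

$(iii)$ $(T-t)^n\|\pd_ru(t)\|_{L^\infty}\to\infty$ for every $n$.
\end{theorem}

\begin{remark}
Theorem \ref{T1} extends the existence result of \cite{GIN} to the whole range $\ell\ge\gamma$, and confirms the expected form of the rate with $\nu=\frac14$. The remainder tends to zero in every supercritical Sobolev norm. The data form a Lipschitz graph of codimension $1=\ell-1$, which is the structure anticipated in \cite[Remark 1.3]{GIN}.
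\end{remark}

\begin{remark}
If $u$ concentrates $Q$ at some scale $\lambda(t)=o(T-t)$, then $\lambda\,\pd_ru(0,t)\to1$ by Sobolev embedding, so \eqref{hyp} holds. Hence, for smooth data, neither the exponent $\frac14$ nor the constant in \eqref{rate} can be changed. Every $\ell\ge3$ occurs in case $(ii)$, by \cite{GIN}.
\end{remark}

\begin{remark}
Theorem \ref{T2} falls short of a classification of all type II solutions. It does not exclude a type II solution for which both conditions in \eqref{hyp} fail, and it gives no profile in case $(iii)$. We also do not determine the nature of the blowup for $A>A_*(h)$.
\end{remark}

\noindent\textbf{- Notation.} Given a time $T_0$, we use the null coordinates
$$x=T_0-t-r,\qquad z=T_0-t+r,\qquad r=\frac{z-x}2.$$
Both decrease towards the future. The lines $x=\text{const}$ are the incoming rays, the lines $z=\text{const}$ are the outgoing rays, and $x=z$ is the axis. From Section \ref{S2} on, the arguments of functions are $(x,z)$. We write $\theta(x)$ for the value of $\pd_ru$ at the axis point $(x,x)$, and
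$$\Delta(x_0,z_0)=\{x_0\le x\le z\le z_0\},\qquad |f|_j=\max_{0\le i\le j}|r^i\pd_x^if|.$$
Thus $|f|_j$ is a function of the point. Our unknowns are
$$\Psi=r^3u,\qquad w=\frac\pi2-u,\qquad\psi=r^3w,\qquad p=-\pd_x\psi.$$
We call $p$ the incoming radiation. We extend $Q$ as an odd function, and $f\approx g$ means $C^{-1}g\le f\le Cg$.

We use the following standard facts (see e.g. \cite[Chapter VI]{Hor}). With $g(u)=2u-\sin2u$, the function $v=u/r$ solves
\begin{equation}\label{veq}
\pd_t^2v-\Delta_{\R^9}v=3r^{-3}g(rv),
\end{equation}
whose right hand side is smooth on $\R^9\times\R$. So the maximal time is lower semicontinuous, solutions depend smoothly on their data in domains of dependence, and they can be continued while $v$ is bounded. Away from the axis, \eqref{Pb} is a one dimensional wave equation with a globally Lipschitz nonlinearity. Therefore $u$ extends smoothly to $\{t<T+r\}$, with continuous dependence on the data.

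\medskip
\noindent\textbf{- Strategy of the proof.} We use neither approximate profiles nor modulation.

$(i)$ \emph{Radial comparison.} The difference of two solutions solves a one dimensional wave equation with a nonnegative potential. Read as an evolution in $r$, this equation obeys a maximum principle of the classical type of Agmon, Nirenberg and Protter \cite{ANP}. This gives $p\ge0$ and scale invariant bounds for every smooth solution.

$(ii)$ \emph{Dynamics on the light cone.} Near the equator, $\psi_{xz}=-256\,\psi^3(z-x)^{-8}$ to leading order. The free wave $\psi=\frac c3(z^3-x^3)$, for which $p=cx^2$, is the neutral mode. Inserting it into the cubic term and reading off the coefficient of $x^2$ on the cone $x=0$ gives
$$z\frac{dc}{dz}=256\cdot36\cdot\frac{c^3}{27}=\frac{1024}3c^3,\qquad\text{so that}\qquad c\sim\Big(\frac{2048}3|\log z|\Big)^{-1/2}.$$
The logarithm is thus created on the light cone, whereas in \cite{Bie,Gho} it comes from the tail of $Q$. This equation is a dynamical version of the compatibility conditions on the cone for self-similar profiles \cite{CST,BBM}. The alternative between a dominant neutral mode and exponential decay follows the parabolic model of \cite{FK,MZ}.

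$(iii)$ \emph{The inner region.} If $p$ is small, positive and slowly varying, we show that the solution is close to $Q(r/\lambda)$ with $a_0\lambda^2=2p$. The proof is by compactness. It uses the rigidity of non-radiating solutions, in the spirit of Duyckaerts, Kenig and Merle \cite{DKM}, a doubling argument as in \cite{PQS}, and the transport identities behind the conservation laws of Newman and Penrose \cite{NP}.

$(iv)$ \emph{The threshold.} For a limit of regular solutions, $p\ge0$ on both sides of the cone. If such a solution left the neutral regime, then $p$ would become positive and slowly varying, and by $(iii)$ there would be no singularity.

\medskip
Section \ref{S2} contains the a priori estimates and the system on the cone. In Section \ref{S3} we prove both theorems, assuming two propositions on the inner region. These are proved in Section \ref{S4}.

\section{Structure of the flow in null coordinates.}\label{S2}

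\subsection{Comparison in the radial direction.}
Since $\pd_t^2-\pd_r^2=4\pd_x\pd_z$, equation \eqref{Pb} takes either of the forms
\begin{equation}\label{null}
4\Psi_{xz}=-3r(2u+\sin2u),\qquad\qquad p_z=N:=\tfrac34\,r\,g(w).
\end{equation}
We have $g'(w)=4\sin^2w$ and $g(w)=\frac43w^3+O(w^5)$. Hence
\begin{equation}\label{Nb}
0\le N\le r^{-8}\psi^3\quad\text{if }w\ge0,\qquad\qquad|N|_j\le Cr|w|_j^3.
\end{equation}
The last constant is absolute for $j\le3$. For larger $j$ it depends on $j$ and on a bound for $|w|_j$. For two solutions $u,\tilde u$, the difference $\phi=\Psi-\tilde\Psi=\tilde\psi-\psi$ solves
\begin{equation}\label{V}
4\phi_{xz}+V\phi=0,\qquad V=\frac{12}{r^2}\int_0^1\cos^2\big(\sigma u+(1-\sigma)\tilde u\big)\,d\sigma\ge0.
\end{equation}

\begin{lemma}[Radial comparison]\label{Lcomp}
Let $\Delta=\Delta(x_0,z_0)$. Suppose that $\phi\in C^2(\Delta)$ is positive for small $r>0$, that $\nabla\phi=0$ on the axis, and that $-4\phi_{xz}\ge V\phi$ with $V\ge0$. Then $\phi\ge0$ and $\phi_z\ge0\ge\phi_x$ in $\Delta$.

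In particular, if $u$ is a smooth solution on $\Delta$ and $K_-\le\theta\le K_+$ on $[x_0,z_0]$, then
\begin{equation}\label{comp}
Q(K_-r)\le u\le Q(K_+r)\quad\text{in }\Delta.
\end{equation}
\end{lemma}

\begin{proof}
Integration from the axis gives
$$\phi_z(x,z)\ge\frac14\int_x^z(V\phi)(x',z)\,dx',\qquad-\phi_x(x,z)\ge\frac14\int_x^z(V\phi)(x,z')\,dz'.$$
Suppose that $(x,z)$ is a zero of $\phi$ with the least positive $r$. Then $\phi(x,\cdot)$ is nondecreasing on $[x,z]$ and positive near the axis, which is absurd. This proves the first statement. For \eqref{comp}, apply it to \eqref{V} with $\tilde u=Q(Kr)$, where $K<K_-$ or $K>K_+$, and let $K\to K_\pm$.
\end{proof}

\begin{lemma}[A priori bounds]\label{Lap}
Let $u$ be a smooth solution on $\Delta(x_0,z_0)$. The constants below are absolute.

$(i)$ We have $|u|<\frac\pi2$, $0\le p\le Cr^2$, $0\le\psi_z\le Cr^2$ and $|u|_2\le C$. Moreover $p$ is nondecreasing in $z$.

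$(ii)$ If $|\pd_x^3p(x,z_0)|\le B$ for $x_0\le x\le x_1$, then $|u|_4\le C_*$ wherever $x+r\le x_1$ and $Br\le1$.
\end{lemma}

\begin{proof}
$(i)$ By \eqref{comp}, $0<w<\pi$, so $0\le N\le Cr$. The claims on $p$ and $\psi_z$ follow from
\begin{equation}\label{axis}
p(x,z)=\int_x^zN(x,z')\,dz',\qquad\psi_z(x,z)=\int_x^zN(x',z)\,dx'.
\end{equation}
Thus $|w|_1\le C$ and $|N_x|\le C$. Differentiating the first formula gives $|p_x|\le Cr$.

$(ii)$ By $(i)$, $|\pd_zp_{xx}|\le C/r$ and $|\pd_zp_{xxx}|\le Cr^{-2}(1+|p_{xx}|)$. We integrate the first inequality from $z$ and the second from $z_0$. For $x\le x_1$ and $Br\le1$ this gives
\begin{equation}\label{p3}
|p_{xxx}(x,z)|\le B+C\int_r^\infty\Big(1+|p_{xx}(x,z)|+\log\frac\rho r\Big)\frac{d\rho}{\rho^2}\le\frac Cr\big(1+|p_{xx}(x,z)|\big).
\end{equation}
By Gronwall's lemma, all values of $1+|p_{xx}|$ on the segment $[x,x+r]\times\{z\}$ are comparable. Since $|p_x|\le Cr$, the mean value theorem gives a point of this segment where $|p_{xx}|\le C$. So $|p_{xx}(x,z)|\le C$, and \eqref{p3} concludes the proof.
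\end{proof}

\subsection{Transport along the incoming rays.}
Let $D=r^2\pd_x$. Note that $|f|_j\approx\max_{i\le j}r^{-i}|D^if|$, and that along an outgoing ray $D$ is the derivative with respect to $2/r$.

\begin{lemma}[Transport identities]\label{LNP}
Let $r^{-4}\phi$ be smooth up to the axis, with trace $\alpha(x)$ there, and let $G=r^2\phi_{xz}+3\phi$.

$(i)$ We have $\pd_z(r^{-8}D^4\phi)=r^{-8}D^3G$, and $r^{-8}D^4\phi=\frac{105}2\alpha$ on the axis.

$(ii)$ Let $n\le2$. If $|\phi|_n+|G|_n\le Kr^4$ on a segment of an incoming ray which ends on the axis, then $|\phi|_{n+1}\le CKr^4$ on this segment.
\end{lemma}

\begin{proof}
We have $\pd_zD\phi=r^{-1}D\phi-3\phi+G$, $[\pd_z,D]=r^{-1}D$ and $D(r^{-1})=\frac12$. By induction,
$$\pd_z\big(r^{-2n-2}D^{n+1}\phi\big)=r^{-2n-2}\Big(\frac{n(n+1)-12}4D^n\phi+D^nG\Big).$$
The case $n=3$ and $D^4r^4=\frac{105}2r^8$ give $(i)$. For $n\le2$, the function $r^{-2n-2}D^{n+1}\phi$ vanishes on the axis and the right hand side is $O(Kr^{2-n})$. Integration gives $(ii)$.
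\end{proof}

For $\phi=\Psi$ we have $G=\frac34r^3g(u)$. Setting $H=r^{-8}D^4\Psi$ and $\Gamma=r^{-8}D^3G$, we obtain
\begin{equation}\label{H}
H_z=\Gamma,\qquad H(x,x)=\tfrac{105}2\theta(x),\qquad|H|\le Cr^{-1}|u|_4,\qquad|\Gamma|\le Cr^{-2}|u|_3^3.
\end{equation}
In a triangle $\Delta$ we have $|u|_2\le C$, so $|G|_n\le C|\Psi|_n$ for $n\le2$. Hence \eqref{comp} and Lemma \ref{LNP}$(ii)$ show that
\begin{equation}\label{Kr}
|\theta|\le K\ \text{ on }[x_0,z_0]\quad\Longrightarrow\quad|u|_3\le CKr\ \text{ in }\Delta(x_0,z_0).
\end{equation}

In the rest of this section $u$ is a smooth solution with $T<\infty$, and $T_0=T$. Then $u$ is smooth for $z>0$. By continuity, the above estimates extend to the cone $x=0$, $0<z\le T$, with non-strict inequalities.

\begin{lemma}[Blowup criterion]\label{Lcont}
The function $\theta(x)$ is unbounded as $x\downarrow0$.
\end{lemma}

\begin{proof}
Suppose that it is bounded. By \eqref{Kr} and \eqref{H}, $|u|_3\le Cr$ and $|H|\le C_0$ for $0\le x\le z\le T$. Let $B(z)$ be the supremum of $|H(x,z)|$ over $-\min(z,\delta_0)\le x\le0$. For such $x$, Taylor's formula from $x=0$ gives $|u|_3\le C(1+B(z))z$. Therefore
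$$B(z)\le B(z_1)+C\int_z^{z_1}(1+B(z'))^3z'\,dz',\qquad 0<z\le z_1.$$
Choose $z_1$ small, and then $\delta_0>0$ so small that $B(z_1)\le C_0+1$. A continuity argument gives $B\le C_0+2$. Thus $u/r$ is bounded near the singular point for $t<T$, which contradicts the maximality of $T$.
\end{proof}

\subsection{The dynamical system on the light cone.}
Fix $z_1\in(0,T)$ and $\delta_0>0$. For $0<z\le z_1$ let $s=\log(z_1/z)$ and $I_z=[-\min(z,\delta_0),z/2]$, and set
$$W=z^{-3}\psi(0,z)\ge0,\qquad c_j=\frac{z^{j-2}}{j!}\pd_x^jp(0,z)\quad(j=0,1,2),\qquad R=z\sup_{x\in I_z}|\pd_x^3p(x,z)|,$$
$$m=W+|c_0|+|c_1|+|c_2|+R.$$
We regard these as functions of $z$ or of $s$, and a dot denotes $d/ds$. For $x\in I_z$ we have $r\approx z$ and
\begin{equation}\label{taylor}
p(x,z)=c_0z^2+c_1zx+c_2x^2+O(Rz^2),\qquad|w|_4\le Cm.
\end{equation}

\begin{lemma}[System on the cone]\label{Lsys}
As long as $m\le1$, the following hold with absolute constants:
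\begin{gather}
\dot c_j=(2-j)c_j-n_j,\qquad|n_j|\le Cm^3,\qquad n_2=9216\,W^3+O\big(m^2(|c_0|+|c_1|)+m^5\big),\label{O1}\\
R(s)\le e^{-s}R|_{s=0}+C\int_0^se^{s'-s}m(s')^3\,ds',\label{O2}\\
W(z)=\tfrac13c_2(2z)+O\big((|c_0|+|c_1|+R+m^{9/7})(2z)\big),\qquad z\le z_1/2.\label{O3}
\end{gather}
\end{lemma}

\begin{proof}
The equation in \eqref{O1} holds with $n_j=z^{j-1}\pd_x^jN(0,z)/j!$, and \eqref{Nb} bounds $n_j$. Up to quintic terms, $N=256\,\psi^3(z-x)^{-8}$. The terms of $n_2$ in which a derivative falls on $\psi$ contain a factor $c_0$ or $c_1$. The remaining term is $256\cdot36\,W^3$. Since $I_z$ increases with $z$, we obtain \eqref{O2} by integrating $\pd_z\pd_x^3p=\pd_x^3N$ from $z_1$.

For \eqref{O3} we start from $\psi(0,z)=\int_0^zp(x,z)\,dx$. Let $m'=m(2z)$. By Lemma \ref{Lap}$(i)$, $\psi\le\psi(0,2z)\le Cm'z^3$ in $\Delta(0,2z)$. For $0\le x\le z$, \eqref{Nb} and $p\ge0$ then give
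$$0\le p(x,2z)-p(x,z)\le C\min\big\{m'z^2,\ m'^3z^9(z-x)^{-7}\big\}.$$
The integral of the right hand side over $[0,z]$ is $O(m'^{9/7}z^3)$. It remains to integrate the expansion \eqref{taylor} of $p(x,2z)$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2} assuming technical results.}\label{S3}

\subsection{Two results on the inner region.}
The following notion is invariant under scaling.

\begin{definition}[Slowly varying radiation]
Let $M\ge1$ and $0<b\le1$. A smooth solution on $\Delta(x_0,x_0+Z)$ is \emph{$(M,b)$-slow} if, on the side $z=x_0+Z$,
\begin{gather*}
p(x_0,z)\ge M^{-1}b^2Z^2,\qquad\qquad p(x,z)\le Mb^2Z^2\quad\text{for }x_0\le x\le z,\\
|\pd_x^jp(x,z)|\le Mb^2Z^{2-j}\quad\text{for }j=1,2,3\text{ and }x_0\le x\le x_0+Z/3.
\end{gather*}
\end{definition}

\begin{proposition}[The radiation determines the scale]\label{P1}
For all $M$ and $\eta>0$ there is $b_0>0$ such that every $(M,b)$-slow solution with $b\le b_0$ satisfies
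$$\Big|\theta(x_0)\sqrt{2p(x_0,x_0+Z)/a_0}-1\Big|\le\eta.$$
\end{proposition}

\begin{proposition}[Linear estimate in the inner region]\label{P2}
Let $u,\tilde u$ be $(M,b)$-slow on $\Delta=\Delta(x_0,x_0+Z)$, rescaled so that $bZ=1$. Assume that $M^{-1}\le\theta,\tilde\theta\le M$ on $[x_0,x_0+Z]$, and let $V$ be as in \eqref{V}. Let $r^{-4}\phi$ be smooth on $\Delta$ with trace $\alpha$, and put $S=4\phi_{xz}+V\phi$. Suppose that
\begin{gather*}
|\alpha|\le\sA,\qquad\qquad|S|_3\le\sB\min(r^4,r^{-5})\quad\text{in }\Delta,\\
|\pd_x^j\phi(x,x_0+Z)|\le\sB Z^{1-j}\quad\text{for }1\le j\le4\text{ and }x_0\le x\le x_0+Z/3.
\end{gather*}

$(i)$ On the ray $x=x_0$ we have $|\sin2u|_3\le C_M\min(r,r^{-2})$ and $|\phi|_3\le C_M(\sA+\sB)\min(r^4,r)$.

$(ii)$ For every $\eta>0$ there are $b_0$ and $C$, depending only on $M$ and $\eta$, such that $|\alpha(x_0)|\le C\sB+\eta\sA$ if $b\le b_0$.
\end{proposition}

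\subsection{Classification of the dynamics on the cone.}\label{S32}
Let $u$ satisfy \eqref{hyp}, and let $T_0=T$.

\medskip
\noindent\emph{- Step 1: Smallness of $m$.} Under the first condition in \eqref{hyp} we may assume that $\theta\ge K_0/z$ on $(0,z]$ for small $z$. Then \eqref{comp} gives $u(0,z)\ge Q(K_0/2)$. So if $K_0$ is large, in both cases we may assume that $w(0,z)\le\eta_0$ for small $z$.

As $\psi$ decreases in $x$, we get $0\le w\le8\eta_0$ for $0\le x\le z/2$. Lemma \ref{Lap}$(ii)$ gives $|w|_4\le C$ there for small $z$, and interpolation gives $|w|_3\le C\eta_0^{1/4}$. Integrating $\pd_z\pd_x^3p=\pd_x^3N$, we find $z|\pd_x^3p|\le C\eta_0^{3/4}+o(1)$ for $0\le x\le z/2$. We can therefore choose $z_1$, and then $\delta_0$, such that $R(z_1)\le C\eta_0^{1/4}$ and $m-R\le C\eta_0^{1/4}$ on $(0,z_1]$. By \eqref{O2} and continuity,
$$m\le\eta:=C\eta_0^{1/4}\quad\text{on }(0,z_1].$$
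We take $\eta_0$ to be a sufficiently small absolute constant.

\medskip
\noindent\emph{- Step 2: The alternative.} Let $\bar m(s)=\sup_{s'\ge0}e^{-|s-s'|/4}m(s')$. Then $m\le\bar m\le\eta$ and $\bar m(s')\le e^{|s-s'|/4}\bar m(s)$. Since $c_0$ and $c_1$ are bounded,
\begin{equation}\label{future}
c_j(s)=\int_s^\infty e^{(2-j)(s-s')}n_j(s')\,ds',\qquad j=0,1.
\end{equation}
Together with Lemma \ref{Lsys}, this gives
\begin{equation}\label{slave}
|c_0|+|c_1|+|\dot c_2|\le C\bar m^3,\qquad R\le e^{-s}+C\bar m^3,\qquad|W-\tfrac13c_2|\le C(e^{-s}+\bar m^{9/7}).
\end{equation}
Hence $m\le C(|c_2|+e^{-s}+\eta^{2/7}\bar m)$ and $|c_2(s')-c_2(s)|\le C\eta^2e^{|s-s'|/4}\bar m(s)$. We insert these bounds into the definition of $\bar m$ and absorb the small terms, to obtain
$$\bar m\le C(|c_2|+e^{-s/4}).$$

If $|c_2|\le e^{-s/4}$ for all $s$, then $m=O(z^{1/4})$. We call this the \emph{decaying case}. Otherwise $|c_2|>e^{-s/4}$ at some time. While this inequality holds, $\bar m\le C|c_2|$ and $|\dot c_2|\le C\eta^2|c_2|$, so it holds at all later times. Then \eqref{O1} and \eqref{slave} give
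$$\dot c_2=-\tfrac{1024}3c_2^3\big(1+O(|c_2|^{2/7})\big),\qquad W=\tfrac13c_2\big(1+O(|c_2|^{2/7})\big).$$
Since $W\ge0$, we have $c_2>0$. In this \emph{neutral case} we conclude that
\begin{equation}\label{neutral}
c_2\sim\big(\tfrac{2048}3|\log z|\big)^{-1/2},\qquad W\sim\tfrac13c_2,\qquad|c_0|+|c_1|+R=o(c_2).
\end{equation}
By \eqref{taylor}, $\psi=\frac13c_2(z^3-x^3+o(z^3))$ on $I_z$. At $t=T$ we have $x=-r$ and $z=r$, so $w\sim\frac23c_2$. This is \eqref{final}.

In both cases higher derivatives follow by induction on $j\ge3$ from
\begin{equation}\label{high}
\sup_{I_z}|\pd_x^jp|\le C_j\Big(1+\int_z^{z_1}\sup_{I_{z'}}|w|_j^3\;z'^{\,1-j}\,dz'\Big),
\end{equation}
which is a consequence of \eqref{Nb}. For every $j$ and small $z$ we get $|w|_j\le C_j|\log z|^{-1/2}$ on $I_z$ in the neutral case, and $|w|_j\le C_jz^{1/4}$ in the decaying case.

\medskip
\noindent\emph{- Step 3: The decaying case.} Suppose that $|w|_j\le C_jz^\beta$ on $I_z$ for all $j$, where $\beta=3^n/4$ for some $n\ge0$. Then $|\pd_z\pd_x^jp|\le C_jz^{1+3\beta-j}$, and $3\beta$ is not an integer. For $j<2+3\beta$ it follows that $\pd_x^jp(0,z)=j!f_j+O(z^{2+3\beta-j})$ with constants $f_j$. For $j>2+3\beta$, \eqref{high} gives $\pd_x^jp=O(z^{2+3\beta-j})$ on $I_z$. By Taylor's formula,
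\begin{equation}\label{expand}
\Big|p-\sum_{j<2+3\beta}f_jx^j\Big|_i\le C_iz^{2+3\beta}\quad\text{on }I_z,\text{ for all }i.
\end{equation}
Since $p=O(z^{2+\beta})$, we have $f_0=f_1=f_2=0$. We also recall that
\begin{equation}\label{psi0}
0\le\psi(0,z)\le\int_0^zp(x,2z)\,dx.
\end{equation}
If all the $f_j$ in \eqref{expand} vanish, then \eqref{expand} and \eqref{psi0} give our assumption with $3\beta$ in place of $\beta$, and we repeat the argument.

If this never stops, then $\psi(0,z)=O(z^n)$ for every $n$. Since $\psi$ decreases in $x$, it follows that $w\to0$ at the radius $r=(T-t)^{n+1}$, for every $n$. As $u=0$ on the axis, we are in case $(iii)$ of Theorem \ref{T2}. Otherwise there is a first nonzero coefficient $f_\ell$, with $\ell\ge3$. It is positive because $p\ge0$ for $x\ge0$.

\subsection{Control of the Sobolev norms and conclusion of Theorem \ref{T2}.}
In the neutral case put $\ell=2$ and $b(z)^2=(\frac{2048}3|\log z|)^{-1/2}$. In the last case of Step 3 put $b(z)^2=f_\ell z^{\ell-2}$. We have proved that, on $I_z$ and as $z\to0$,
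\begin{equation}\label{outer}
p=b(z)^2z^2\big((x/z)^\ell+o(1)\big),\qquad|w|_j\le C_jb(z)^2\quad\text{for all }j.
\end{equation}
Since $p(x,4x_0)\le p(x,8x_0)$, the solution is $(M,b(x_0))$-slow on $\Delta(x_0,4x_0)$ for a fixed $M$ and all small $x_0$. Proposition \ref{P1} gives
\begin{equation}\label{theta}
\theta(x)^{-1}\sim\sqrt{2/a_0}\;b(x)\,x\quad\text{as }x\to0.
\end{equation}
So $\lambda(t):=1/\theta(T-t)$ obeys \eqref{rate} if $\ell=2$, and $\lambda(t)\sim c(T-t)^{\ell/2}$ if $\ell\ge3$. It remains to prove \eqref{conc}.

We claim that for every $k\ge1$ and small $z$,
\begin{align}
|\pd_t^ku|_3&\le C_kx^{-k}\min\big\{r\theta(x),(r\theta(x))^{-2}\big\}&&\text{if }x\ge z/4,\label{sym1}\\
|\pd_t^kw|_j&\le C_{j,k}\,b(z)^2z^{-k}&&\text{on }I_z,\text{ for all }j.\label{sym2}
\end{align}
Assume these bounds for the orders $1,\dots,k-1$. From $\pd_tp=-\pd_xp-N$ we get
$$\pd_t^kp=(-\pd_x)^kp-\sum_{i=0}^{k-1}(-\pd_x)^{k-1-i}\pd_t^iN.$$
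By \eqref{outer} and \eqref{sym2},
\begin{equation}\label{sym3}
|\pd_t^kp|_j\le C_{j,k}\,b(z)^2z^{2-k}\quad\text{on }I_z,\text{ for all }j.
\end{equation}
We apply Proposition \ref{P2} on $\Delta(x_0,4x_0)$ with $\tilde u=u$ and $\phi=\pd_t^k\Psi$, so that $\alpha=(-1)^k\theta^{(k)}$. The hypothesis on $\theta$ follows from \eqref{theta}, after enlarging $M$. Each term of $S$ is a multiple of $r\sin(2u)\,\pd_t^iu\,\pd_t^{k-i}u$, or of $r$ times a smooth function of $u$ times at least three time derivatives of $u$ of total order $k$. Only derivatives of order less than $k$ occur. After the rescaling to $bZ=1$, the bounds \eqref{sym1}, \eqref{sym3} and the bound on $\sin2u$ allow us to take $\sB=C_kZ^{-k}$. Let $y(x)=x^k|\theta^{(k)}(x)|/\theta(x)$. Proposition \ref{P2}$(ii)$, with $\eta$ small in terms of $k$, gives
$$y(x_0)\le C_k+\tfrac12\max_{[x_0,4x_0]}y\quad\text{for small }x_0.$$
Hence $y$ is bounded, and Proposition \ref{P2}$(i)$ gives \eqref{sym1} at order $k$. Finally \eqref{sym2} follows from \eqref{sym3} and from \eqref{sym1} at $x=z/2$. This proves the claim.

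By the claim, \eqref{comp} and \eqref{outer}, the function $v=u/r$ satisfies $|\pd_t^kv|\le C_k(\lambda+r)^{-1-k}$ for all $k\ge0$ and $t$ near $T$. Away from the singular point this holds because $u$ is smooth and compactly supported. We differentiate \eqref{veq} in time and apply interior elliptic estimates on balls of radius $(\lambda+r)/2$ in $\R^9$. By induction on $n$,
$$|\nabla^n\pd_t^kv|\le C_{n,k}(\lambda+r)^{-1-k-n}.$$
Consider the two functions $\varepsilon(\rho,t)/\rho$ and $\lambda(\pd_tu)|_{r=\lambda\rho}/\rho$ of $\rho=r/\lambda$. Their derivatives of order $n$ are $O((1+\rho)^{-1-n})$ and $O((1+\rho)^{-2-n})$ respectively. They tend to zero locally uniformly, by \eqref{comp}, \eqref{theta} and \eqref{sym1}, and hence in $C^\infty_{\rm loc}(\R^9)$. In a dyadic partition of unity, the piece $\rho\approx2^i$ contributes $O(2^{i(7/2-\mu)})$ to the norm in \eqref{conc}. This is summable for $\mu>7/2$, so \eqref{conc} holds. Theorem \ref{T2} is proved.

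\subsection{Evolution of the initial data.}
We turn to Theorem \ref{T1}. Let $T_0=10$, $\kappa=a_0\lambda_0^2/2$ and $\psi_0(r)=r^3(\frac\pi2-Q(r/\lambda_0))$. The function $\psi_0$ is convex and $\psi_0'$ increases from $0$ to $2\kappa$. By \eqref{Nb}, $\psi_0''=O(\kappa^3r^{-5})$. Differentiating the equation, we get $\psi_0'=2\kappa+O(\kappa^3)$ in $C^n([\frac14,\infty))$ for every $n$. In the rest of this section, constants are independent of $\kappa$ unless written $C_\kappa$.

\begin{lemma}[Initial layer]\label{Linit}
For small $\kappa$ there is $\varrho>0$ such that, for $A\in[0,2]$ and $\|h\|\le\varrho$, the solution is smooth on $\mathcal D=\{t\ge0,\ x\ge-3,\ z\ge\frac32\}$ and
\begin{equation}\label{E}
\psi=\psi_0(r)-\kappa A\int_x^{20-z}\zeta+\Ec,\qquad\|\Ec\|_{C^5}\le C\kappa^3,\qquad\|\Ec(h)-\Ec(\tilde h)\|_{C^5}\le C_\kappa\|h-\tilde h\|.
\end{equation}
The norms are taken in $(x,z,A)\in\mathcal D\times[0,2]$. Moreover $T>12$ if $A=0$.
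\end{lemma}

\begin{proof}
Let $h=0$. By finite speed of propagation, $u=Q(r/\lambda_0)$ and $\Ec=0$ for $x\ge1$. In the rest of $\mathcal D$ we have $r\ge\frac14$. The integral term in \eqref{E} is the free wave generated by the initial velocity. So $\Ec$ has zero Cauchy data and solves
$$4\Ec_{xz}=3r\big(g(r^{-3}\psi_0)-g(r^{-3}\psi)\big).$$
Here $\psi_0$ and the free wave are $O(\kappa)$ in every $C^n$ norm, and $g$ is cubic. Picard iteration along the characteristics gives $\|\Ec\|_{C^5}\le C\kappa^3$. If $A=0$, the solution is stationary near the axis until $t=20$. For fixed $\kappa$, the statements for small $h$ follow from the smooth dependence on the data.
\end{proof}

Let $f=1-A\zeta$. On the ray $z=10$ we obtain
\begin{equation}\label{top}
p\le C\kappa\quad\text{on }[-3,10],\qquad p=\kappa f+O(\kappa^3)\quad\text{in }C^3([-3,9]).
\end{equation}
Fix $h$ and call $A$ \emph{regular} if $T>12$. The regular values form a relatively open subset of $[0,2]$ which contains $0$. For regular $A$, Lemma \ref{Lap} gives $p\ge0$ in $\Delta(-2,10)$. By \eqref{top} at $x=0$, this forces
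\begin{equation}\label{Aup}
A\le1+C\kappa^2.
\end{equation}
So $2$ is not regular. Hence there is at least one \emph{critical} value, by which we mean a value that is not regular but is a limit of regular ones.

Let $A$ be critical, and let $x_*=10-T\in[-2,\frac32)$. Passing to the limit, we get \eqref{Aup}, as well as $\psi,p,N\ge0$ in the region $\{-2\le x\le z\le10,\ z>x_*\}$. By \eqref{top} and the monotonicity of $p$, we have $p+\psi\le C\kappa$ there. Integrating $\pd_z\pd_x^jp=\pd_x^jN$ from $z=10$, successively for $j=0,\dots,3$, we find in this region
\begin{equation}\label{mid}
\pd_x^jp=\kappa f^{(j)}(x)+O(\kappa^3)\quad\text{for }j\le3,\ r\ge\tfrac1{100},\ x\le9.
\end{equation}

\subsection{Trapping of the critical solutions.}
In this subsection and the next, $b(z)=(\kappa^{-2}+|\log z|)^{-1/4}$.

\begin{proposition}[Critical solutions stay in the neutral regime]\label{Ptrap}
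Critical values satisfy $|A-1|+|x_*|\to0$ as $\kappa\to0$, uniformly in $\|h\|\le\varrho$. There is an absolute $M$ such that the following hold for small $\kappa$, in the coordinates with $T_0=T$.

$(i)$ $|w|_4\le Cb(z)^2$ for $0\le x\le z/2$ and $0<z\le8$, and $c_2\approx b^2$ for $z\le\frac14$.

$(ii)$ $u$ is $(M,b(x_0))$-slow on $\Delta(x_0,4x_0)$ for $0<x_0\le2$.

$(iii)$ $\theta(x)^{-1}\approx b(x)x$ for $0<x\le8$.
\end{proposition}

\begin{proof}
\emph{- Location of the singularity.} Fix $\delta'>0$ and suppose that $f(x_*)\ge\delta'$. By \eqref{top}, $u$ is $(C/\delta',\sqrt\kappa)$-slow on $\Delta(x_0,10)$ for all $x_0>x_*$ close to $x_*$. For small $\kappa$, Proposition \ref{P1} bounds $\theta(x_0)$, which contradicts Lemma \ref{Lcont}. So $A\zeta(x_*)>1-\delta'$. With \eqref{Aup} and the shape of $\zeta$, this proves the first statement.

\medskip
\emph{- The bootstrap.} From now on $T_0=T$. We use Lemma \ref{Lsys} with $z_1=\delta_0=\frac14$, so that $I_z=[-z,z/2]$. The function $f$ is quadratic on $[-\frac12,\frac12]$. For $\frac18\le z\le\frac14$, \eqref{mid} therefore gives, as $\kappa\to0$,
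$$c_2=\kappa(1+o(1)),\qquad|c_0|+|c_1|=o(\kappa),\qquad R=O(\kappa^3),\qquad W=O(\kappa).$$
Let $\delta$ be a small absolute constant. By these estimates and \eqref{O3}, the inequalities
\begin{equation}\label{boot}
0<c_2<2\kappa,\qquad W<c_2,\qquad R<\delta c_2,\qquad|c_0|+|c_1|<\delta c_2
\end{equation}
hold at $z=\frac18$. Let $(z_2,\frac18]$ be the largest interval on which they hold. On $(z_2,\frac14]$ we have $m\le Cc_2$, hence $|\dot c_2|\le C\kappa^2c_2$. Now \eqref{O2}, \eqref{O3} and \eqref{O1} give in turn, on $(z_2,\frac18]$,
\begin{equation}\label{improved}
R\le C\kappa^2c_2,\qquad W=\big(\tfrac13+O(\delta)\big)c_2,\qquad\dot c_2=-\tfrac{1024}3c_2^3\big(1+O(\delta)\big).
\end{equation}
So only the last inequality in \eqref{boot} can fail.

\medskip
\emph{- There is no exit.} Suppose that $z_2>0$. The numbers $\hat c_j=c_j(z_2)/c_2(z_2)$ then satisfy $|\hat c_0|+|\hat c_1|=\delta$. Since $A$ is critical, $p\ge0$ on all of $I_{z_2}$, including its negative part. By \eqref{taylor} at $x=-\hat c_1z_2/2$,
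$$\hat c_0\ge\tfrac14\hat c_1^2-C\kappa^2,\qquad\text{and hence}\qquad\hat c_0\ge\delta^2/20.$$
We also have $p(x,z_2)\le p(x,2z_2)\le Cc_2(z_2)z_2^2$ for $0\le x\le z_2$. Thus $u$ is $(C\delta^{-2},\sqrt{c_2(z_2)})$-slow on $\Delta(x_0,z_2)$ for all small $x_0>0$. For small $\kappa$, Proposition \ref{P1} again contradicts Lemma \ref{Lcont}. Therefore $z_2=0$.

\medskip
\emph{- Conclusion.} Integrating \eqref{improved} gives $c_2\approx b^2$. For $z\le\frac14$, part $(i)$ follows from \eqref{taylor}; for larger $z$ it follows from \eqref{mid}. For $x_0\le\frac1{32}$, \eqref{taylor} and \eqref{boot} give $p(x_0,4x_0)\ge\frac12c_2x_0^2$. Together with $p(x,4x_0)\le p(x,8x_0)$, they also give the upper bounds in $(ii)$. For $\frac1{32}\le x_0\le2$, part $(ii)$ follows from \eqref{mid} and $p\le C\kappa$, because $f(x_0+x_*)$ is bounded below by a positive constant. Part $(iii)$ follows from Proposition \ref{P1} for $x\le2$ and from \eqref{E} for $2\le x\le8$.
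\end{proof}

By part $(i)$, a critical solution satisfies the second condition in \eqref{hyp}, and it is not in the decaying case of Section \ref{S32}. So \emph{every critical solution satisfies \eqref{conc}, \eqref{rate} and \eqref{final}}.

\subsection{Uniqueness of the critical value and conclusion of Theorem \ref{T1}.}
Let $A$ and $\tilde A$ be critical for $h$ and $\tilde h$ respectively. We prove that
\begin{equation}\label{lip}
\mathsf d:=|A-\tilde A|+|x_*-\tilde x_*|\le C_\kappa\|h-\tilde h\|.
\end{equation}
We write each solution in the coordinates centred at its own blowup time. For $0<z\le8$ let $\phi=\psi-\tilde\psi$, $d_j=c_j-\tilde c_j$, and
$$X(z)=\sum_{j=0}^2|d_j|+z\sup_{0\le x\le z/2}|\pd_x^4\phi|,\qquad y(x)=b(x)^3x\,|\theta(x)-\tilde\theta(x)|,\qquad Y(z)=\max_{[z/4,z]}y.$$
By Proposition \ref{Ptrap}, $X$ and $Y$ are bounded, and Proposition \ref{P2} applies on $\Delta(z/4,z)$ with $S=0$. After rescaling we may take $\sA\approx Y/b^2$ and $\sB\approx X/b^2$. For small $\kappa$ we get
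\begin{equation}\label{refl}
|\phi(z/4,z)|\le Cz^3(X+Y)(z),\qquad y(z/4)\le CX(z)+\tfrac12Y(z).
\end{equation}
For $0\le x\le z/2$, it follows that $|\phi|_4\le Cz^3(X+Y)$. We also have $|V|_3\le C\kappa^2z^{-2}$ there. Hence $|\pd_z\pd_x^{j+1}\phi|\le C\kappa^2z^{1-j}(X+Y)$ for $j\le3$.

Let $\Sigma=\sup_{z\le8}z^{1/4}(X+Y)<\infty$. We integrate the equations for $d_0$ and $d_1$ from $z=0$, as in \eqref{future}, and those for $d_2$ and $\pd_x^4\phi$ from $z=8$. This gives
$$z^{1/4}(|d_0|+|d_1|)\le C\kappa^2\Sigma,\qquad z^{1/4}X\le CX(8)+C\kappa^2\Sigma.$$
The second inequality in \eqref{refl} gives $\sup x^{1/4}y\le CY(8)+C\sup z^{1/4}X$. Hence $\Sigma\le C(X+Y)(8)$, and
\begin{equation}\label{cone}
|d_0(8)|+|d_1(8)|\le C\kappa^2(X+Y)(8).
\end{equation}
We evaluate both sides by means of \eqref{E}. The stationary term $\psi_0$ cancels in $\phi$, so
\begin{align*}
(X+Y)(8)&\le C\kappa\,\mathsf d+C_\kappa\|h-\tilde h\|,\\
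|d_0(8)|+|d_1(8)|&\ge\frac\kappa C\sum_{j=0,1}\big|A\zeta^{(j)}(x_*)-\tilde A\zeta^{(j)}(\tilde x_*)\big|-C\kappa^3\mathsf d-C_\kappa\|h-\tilde h\|.
\end{align*}
The map $(A,x)\mapsto(A\zeta(x),A\zeta'(x))$ has an invertible differential at $(1,0)$, so the sum is at least $\mathsf d/C$. For small $\kappa$, \eqref{cone} now implies \eqref{lip}.

Taking $\tilde h=h$ shows that there is exactly one critical value $A_*(h)$, and \eqref{lip} says that $A_*$ is Lipschitz. The set of regular values contains $0$, does not contain $2$, and has $A_*(h)$ as its only boundary point in $[0,2]$. So it equals $[0,A_*(h))$. Theorem \ref{T1} is proved.

\section{Analysis of the inner region.}\label{S4}

This section proves Propositions \ref{P1} and \ref{P2}. It relies only on Lemmas \ref{Lcomp}--\ref{LNP} and on \eqref{H}, \eqref{Kr}.

\subsection{Two Liouville theorems.}
Let $\Delta_\infty=\{0\le x\le z<\infty\}$, a full backward light cone.

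\begin{lemma}[Solutions without incoming radiation]\label{LL1}
Let $F(r,\phi)$ be $C^1$ for $r>0$, with $F(r,0)=0$ and $0\le\pd_\phi F\le C\min(r^{-2},r^{-6})$ for $\phi$ in bounded sets. Let $\phi\in C^1(\Delta_\infty)$ vanish on the axis together with its gradient. If
$$4\phi_{xz}=-F(r,\phi),\qquad|\phi_x|\le C\min(r^2,r^{-4}),$$
then $\phi=0$.
\end{lemma}

\begin{proof}
Integration from the axis gives $|\phi|\le C\min(r^3,1)$, then $|F|\le C\min(r,r^{-6})$ and $|\phi_z|\le C$. Let $P=\int_0^\phi F(r,\sigma)\,d\sigma$, so that $0\le P\le C\min(r^4,r^{-6})$. We have $\pd_z(\phi_x^2+\frac12P)+\pd_x(\phi_z^2+\frac12P)=0$. Integration over $\Delta(0,Z)$ gives
$$E(Z):=\int_0^Z\big(\phi_x^2+\tfrac12P\big)(x,Z)\,dx=\int_0^Z\big(\phi_z^2+\tfrac12P\big)(0,z)\,dz.$$
Thus $E$ is bounded and nondecreasing, and $\phi_z(0,\cdot)\in L^2(0,\infty)$.

Along a sequence $Z_n\to\infty$, the translates $\phi(\cdot+Z_n,\cdot+Z_n)$ converge locally uniformly on $\{x\le z\}$ to a solution $\bar\phi$. Their gradients are integrals of $F$ from the axis, so they converge too. Since $|\phi_z(x,z)-\phi_z(0,z)|\le Cr^{-5}$ and $\phi_z(0,\cdot+Z_n)\to0$ in $L^2_{\rm loc}$, we get $|\nabla\bar\phi|\le Cr^{-4}$.

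Let $\omega$ be the difference between $\bar\phi$ and one of its time translates. Then $|\omega|+|\nabla\omega|=O(r^{-4})$ and $|\omega_{xz}|\le Cr^{-6}|\omega|$. Integrating twice from $r=\infty$ along characteristics, we see that $\Omega(r)=\sup_t|\omega|$ satisfies $\Omega(r)\le C\int_r^\infty\rho^{-5}\Omega(\rho)\,d\rho$. So $\Omega=0$ by Gronwall's lemma. Hence $\bar\phi$ depends only on $r$, and $\bar\phi''=F(r,\bar\phi)$. Multiplying by $\bar\phi$ and integrating gives $\bar\phi=0$. By dominated convergence, $E(Z_n)\to0$. Therefore $E=0$ and $\phi=0$.
\end{proof}

Consider smooth solutions $u_n$ on $\Delta(0,Z_n)$, with $Z_n\to\infty$, such that on each compact set $|u_n|_4\le C_*$ for large $n$. Here $C_*$ is the constant of Lemma \ref{Lap}. By that lemma and \eqref{axis}, a subsequence of $\Psi_n$ converges in $C^1_{\rm loc}(\Delta_\infty)$. We call the corresponding solution $u$ an \emph{ancient limit}. Off the axis, $\pd_x^ju_n$ converges locally uniformly for $j\le3$ by interpolation. The same holds for $j=4$, since by \eqref{H}
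$$H_n(x,z)=-\int_z^{z'}\Gamma_n+O\big((z'-x)^{-1}\big)$$
for each fixed $z'>z$ and large $n$. So an ancient limit satisfies
\begin{equation}\label{anc}
|u|\le\frac\pi2,\qquad|u|_4\le C_*,\qquad H(x,z)=-\int_z^\infty\Gamma(x,z')\,dz'.
\end{equation}
We will use the following form of interpolation:
\begin{equation}\label{interp}
|u|\le\eta\ \text{ and }\ |u|_4\le C_*\ \text{ on }[x,x+r]\times\{z\}\quad\Longrightarrow\quad|u|_3(x,z)\le C\eta^{1/4}.
\end{equation}

\begin{lemma}[Ancient limits near the pole]\label{LL2}
There is an absolute $\eta_1>0$ such that an ancient limit with $|u|\le\eta_1$ for $r\ge2$ vanishes identically.
\end{lemma}

\begin{proof}
\emph{- Decay.} Let $U(\rho)$ be the supremum of $|u|_3$ over $\Delta_\infty\cap\{r\ge\rho\}$. It is bounded and nonincreasing, and $U(4)\le C\eta_1^{1/4}$ by \eqref{interp}. From \eqref{anc} and \eqref{H} we get $|D^4\Psi|\le Cr^7U(r)^3$. For $n\le3$, $D^n\Psi=O(r^{3+n})$. Taylor's formula from the axis, in the variable $2/r$ along an outgoing ray, gives
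$$|D^n\Psi|\le C\int_0^r\rho^{n-3}\,\rho^7U(\rho)^3\,\frac{d\rho}{\rho^2}\le Cr^nJ(r),\qquad J(r):=\int_0^r\rho^2U(\rho)^3\,d\rho.$$
As $r^{-3}J(r)$ is nonincreasing, it follows that $U\le Cr^{-3}J$. For $r\ge4$ and small $\eta_1$ we obtain $J'\le CU^2J/r\le J/r$. So $J=O(r)$ and $U=O(r^{-2})$. Then $J$ is bounded and $U=O(r^{-3})$. In particular $|\Psi_x|\le C\min(r^2,r^{-1})$.

\medskip
\emph{- A Morawetz identity.} By \eqref{null},
$$\pd_z(\Psi_x^2)+\tfrac32\pd_x\big(r^4(u^2+\sin^2u)\big)=\tfrac34r^3\Theta(u),\qquad\Theta(u)=2u^2+3u\sin2u-4\sin^2u.$$
For $0<u\le\frac\pi2$ we have $u>2\sin\frac u2$, so $(u/\sin u)^2>2/(1+\cos u)\ge2(1-\cos u)$. Also $u\cot u\ge\cos u$. Hence $\Theta(u)>2\cos u\sin^2u\ge0$, and $\Theta$ is even. Integration over $\Delta(0,Z)$ gives
\begin{equation}\label{mor}
\frac34\iint_{\Delta(0,Z)}r^3\Theta(u)\,dx\,dz\le\int_0^Z\Psi_x^2(x,Z)\,dx\le C.
\end{equation}
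So $r^3\Theta(u)$ is integrable on $\Delta_\infty$. Since $|\nabla\Psi|\le Cr^2$, the translates $\Psi(\cdot+Z,\cdot+Z)$ tend to zero locally uniformly as $Z\to\infty$. Their gradients do too, by integration of \eqref{null} from the axis. By dominated convergence, the middle term of \eqref{mor} tends to zero. Hence $u=0$.
\end{proof}

\subsection{Proof of Proposition \ref{P1}.}
We normalize $x_0=0$ and $bZ=1$, and let constants depend on $M$. For a slow solution, Lemma \ref{Lap} and \eqref{Nb} give
\begin{equation}\label{sl}
0\le p\le M,\qquad0\le\psi\le2Mr,\qquad0\le p(x,Z)-p(x,z)\le Cr^{-4}.
\end{equation}
Let $u_n$ be $(M,b_n)$-slow with $b_n\to0$. Along a subsequence, $p_n(0,Z_n)\to a_0/(2K^2)$ for some $K>0$. It suffices to show that $\theta_n(0)\to K$.

\medskip
\noindent\emph{- Step 1: Convergence to the harmonic map.} By Lemma \ref{Lap}$(ii)$ with $B=MZ_n^{-3}$ and $x_1=Z_n/3$, any subsequence has an ancient limit $u$. On the side $z=Z_n$ we have $|\pd_xp_n|\le M/Z_n$ for $x\le Z_n/3$. So \eqref{sl} gives $|p-a_0/(2K^2)|\le Cr^{-4}$. The stationary solution $Q(Kr)$ satisfies the same estimate, by \eqref{Qas} and \eqref{Nb}. Let $w_K=\frac\pi2-Q(Kr)$. Lemma \ref{LL1} applies to $\phi=\psi-r^3w_K$ with
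$$F(r,\phi)=3r\big(g(w_K+r^{-3}\phi)-g(w_K)\big).$$
Hence $u=Q(Kr)$.

\medskip
\noindent\emph{- Step 2: There is no structure at smaller scales.} Fix a small absolute $\eta\le\eta_1$, and $r_0\le1$ with $Q(Kr_0)\le\eta/2$. We label points by $(x,r)$, and call a point \emph{bad} if $r\le r_0$ and $|u_n|>\eta$ there. We claim that for large $n$ there is no bad point with $x\le2$.

Suppose the contrary along a subsequence. By Step 1, the supremum $\rho_n$ of the radii of the bad points with $x\le3$ tends to zero. Let $L_n=\rho_n^{-1/2}$. Start from a bad point $(x,r)$ with $x\le2$. If there is a bad point $(x',r')$ with $x\le x'\le x+L_nr$ and $r'\ge2r$, move to it and repeat. The radii at least double, so the total displacement is at most $2L_n\rho_n<1$, and the process stops at some point $(x_n,r_n)$. Translate $x_n$ to $0$ and rescale $r_n$ to $1$. The resulting sequence has an ancient limit with $|u|\le\eta$ for $r\ge2$, and $|u|\ge\eta$ at $x=0$, $r=1$. This contradicts Lemma \ref{LL2}.

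By \eqref{interp}, we conclude that $|u_n|_3\le\eta':=C\eta^{1/4}$ for $x\le1$ and $r\le r_0$.

\medskip
\noindent\emph{- Step 3: A bound on the axis.} Let $x_1\in[0,1)$ maximize $(1-x)|\theta_n(x)|$ on $[0,1]$. Put $K_1=|\theta_n(x_1)|$ and $r_1=\min\{r_0,(1-x_1)/4\}$. Then $|\theta_n|\le2K_1$ on $[x_1,x_1+2r_1]$. By \eqref{Kr}, $|u_n|_3\le\min(CK_1r,\eta')$ on the ray $x=x_1$ for $r\le r_1$. So \eqref{H} gives, with absolute constants,
$$K_1\le\frac C{r_1}+C\int_0^{r_1}\min(K_1r,\eta')^3\,\frac{dr}{r^2}\le\frac C{r_1}+C\eta'^2K_1.$$
For small $\eta$ we get $(1-x_1)K_1\le C/r_0$. Hence $\theta_n$ is bounded on $[0,\frac12]$, uniformly in $n$.

\medskip
\noindent\emph{- Step 4: Conclusion.} By Step 3, \eqref{Kr} and \eqref{H}, $\Gamma_n(0,\cdot)$ is uniformly bounded on compact intervals. By Step 1 it converges pointwise to the function $\Gamma(0,\cdot)$ associated with $Q(Kr)$. For each fixed $z$ and large $n$, \eqref{H} gives
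$$\tfrac{105}2\big(\theta_n(0)-K\big)=-\int_0^z(\Gamma_n-\Gamma)(0,z')\,dz'+O(1/z).$$
We let $n\to\infty$ and then $z\to\infty$. This proves Proposition \ref{P1}.

\subsection{Proof of Proposition \ref{P2}.}
Again $x_0=0$, and constants depend on $M$.

\medskip
\noindent\emph{- Proof of $(i)$.} On the ray $x=0$ we have $|u|_3\le Cr$ by \eqref{Kr}. For $r\ge1$ we have $|w|_0\le Cr^{-2}$ by \eqref{sl}. If $|w|_j\le Cr^{-2}$ on this ray, integration from $z=Z$ gives $|\pd_x^jp|\le C(Z^{-j}+r^{-4-j})$, so $|w|_{j+1}\le Cr^{-2}$. Thus $|w|_3\le Cr^{-2}$, which proves the bound on $\sin2u$. The same estimates hold for $\tilde u$. Hence, on the ray,
\begin{equation}\label{Vb}
|12-r^2V|_3\le Cr^2\quad\text{for }r\le1,\qquad|V|_3\le Cr^{-6}\quad\text{for }r\ge1.
\end{equation}

By \eqref{sl}, $V\le\bar V(r):=\min(12r^{-2},Cr^{-6})$ in all of $\Delta$, where we take $C\ge12$. Let $\bar\phi(r)$ be the solution of
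$$\bar\phi''=\bar V\bar\phi+\min(r^4,r^{-5}),\qquad\bar\phi=2r^4+\tfrac1{18}r^6\quad\text{for }r\le1.$$
It is positive and has a bounded derivative. We may assume that $\sA+\sB=1$. Lemma \ref{Lcomp} applies to $\bar\phi\pm\phi$ and gives
\begin{equation}\label{lin0}
|\phi|+r|\nabla\phi|\le C\min(r^4,r)\quad\text{in }\Delta.
\end{equation}
For $r\le1$ we use Lemma \ref{LNP} with $G=\frac14\big((12-r^2V)\phi+r^2S\big)$. By \eqref{Vb} and \eqref{lin0}, part $(ii)$ of that lemma gives $|\phi|_3\le Cr^4$ on the ray. Then $|G|_3\le Cr^6$, and part $(i)$ gives
\begin{equation}\label{alpha}
\tfrac{105}2\alpha(0)=r^{-8}D^4\phi(0,2r)+O(r^2),\qquad r\le1.
\end{equation}
For $r\ge1$ we use, successively for $j=0,1,2$, the formula
\begin{equation}\label{inward}
\pd_x^{j+1}\phi(x,z)=\pd_x^{j+1}\phi(x,Z)+\frac14\int_z^Z\pd_x^j(V\phi-S)(x,z')\,dz'.
\end{equation}
On the ray it gives $|\pd_x^{j+1}\phi|\le C(Z^{-j}+r^{-4-j})$. Hence $|\phi|_3\le Cr$.

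\medskip
\noindent\emph{- Proof of $(ii)$.} If the statement fails, there is a sequence with $b_n\to0$, $\sA_n=1$, $\sB_n\to0$ and $|\alpha_n(0)|\ge\eta$. By Step 1 of the previous proof, along a subsequence $u_n$ and $\tilde u_n$ converge to rescalings of $Q$. So $V_n$ converges to a potential $V(r)$ with $0\le V\le\bar V$. By \eqref{lin0} we may assume that $\phi_n$ converges locally uniformly, and then in $C^1_{\rm loc}(\Delta_\infty)$ by integration of the equation from the axis. The limit $\phi$ solves $4\phi_{xz}=-V\phi$. Formula \eqref{inward} with $j=0$ gives $|\phi_x|\le Cr^{-4}$. Lemma \ref{LL1} shows that $\phi=0$.

We now apply dominated convergence in \eqref{inward} on the ray $x=0$, successively for $j=0,\dots,3$, using $(i)$ and \eqref{Vb}. This shows that $\pd_x^j\phi_n(0,z)\to0$ for all $j\le4$ and $z>0$. By \eqref{alpha}, $\limsup|\alpha_n(0)|\le Cr^2$ for every $r\in(0,1]$. This contradicts $|\alpha_n(0)|\ge\eta$, and Proposition \ref{P2} is proved.

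\end{document}
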